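\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.2cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\def\SS{{\mathbb S}}
\def\RR{{\mathbb R}}
\def\e{{\varepsilon}}

\begin{document}
\title[Uniqueness of extremals on the sphere]{Uniqueness of Sobolev and Log Sobolev extremals on the sphere and minimizers of Perelman's entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{58J05, 35A02, 35J61, 53E20}
\keywords{Log Sobolev inequality, ground states, uniqueness, Morse index, $\mathcal W$-entropy}

\begin{abstract}
We prove that on the round sphere $\SS^n$, $n\ge2$, the extremal of the Log Sobolev functional, and of each subcritical Sobolev functional, is unique up to rotations for every value of the scale parameter. When it is not constant, it is non-degenerate modulo rotations. This is the spherical counterpart of the theorems of Kwong and of Mancini and Sandeep on Euclidean and hyperbolic space. More generally, we classify all positive solutions of the Euler--Lagrange equation with Morse index at most $n+1$. As consequences, we determine the minimizers of Perelman's $\mathcal W$-entropy at all scales on round spheres and cylinders, and we prove uniqueness of the optimal potential in Keller's problem on the sphere. The main new ingredient is a pointwise convexity estimate for monotone solutions.
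\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Let $\SS^n\subset\RR^{n+1}$ be the unit sphere, $n\ge2$. Fix $\lambda>0$ and $2\le p<2^*$, where $2^*=2n/(n-2)$ if $n\ge3$ and $2^*=\infty$ if $n=2$. An \emph{extremal}, or ground state, is a non-negative minimizer, under the constraint $\|v\|_{L^p}=1$, of
\begin{equation}\label{funct}
\int_{\SS^n}\Big(|\nabla v|^2+\frac{\lambda}{p-2}\,v^2\Big)\quad\text{if }p>2,
\qquad
\int_{\SS^n}\big(|\nabla v|^2-\lambda v^2\ln v\big)\quad\text{if }p=2.
\end{equation}
Extremals exist, and a multiple $u$ of each of them is a positive solution of
\begin{equation}\label{EL}
-\Delta u=\frac{\lambda}{p-2}\,(u^{p-1}-u)\quad\text{if }p>2,
\qquad
-\Delta u=\lambda u\ln u\quad\text{if }p=2.
\end{equation}
For $p=2$ this is the problem of minimizing G.~Perelman's $\mathcal W$-entropy \cite{P} at the scale $\tau=1/(2\lambda)$.

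The range $\lambda\le n$ is classical. There the extremals are constant, and one obtains the sharp inequalities of Mueller and Weissler \cite{MW}, Bidaut-V\'eron and V\'eron \cite{BV} and Beckner \cite{Be}; see also \cite{GS,DEKL}. For $\lambda>n$ the constant is unstable and the extremals break the symmetry. Moreover, for $p>2$ equation \eqref{EL} is known to have more and more geometrically distinct positive solutions as $\lambda$ grows, even among axially symmetric functions \cite{BL,JLX,HP}. The minimum of \eqref{funct} in this range was studied by Dolbeault, Esteban and Laptev \cite{DEL}, who showed that it governs the sharp eigenvalue bounds for Schr\"odinger operators on $\SS^n$.

This leaves the question whether the extremal is unique up to rotations for every $\lambda>n$. On the other two simply connected space forms the corresponding question is settled. Uniqueness of ground states on $\RR^n$ is due to Coffman \cite{Co} in a model case and to Kwong \cite{Kw} in general; see \cite{Ca,DMS} for the logarithmic problem. On hyperbolic space it is due to Mancini and Sandeep \cite{MS}. On the sphere, perturbation methods apply when $\lambda$ is close to $n$ or very large, but to our knowledge the question has remained open for general $\lambda$.
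\medskip

We answer it affirmatively, in a stronger form. Call a positive solution of \eqref{EL} \emph{monotone} if it depends only on the distance $\theta$ from some point, its \emph{pole}, and has negative derivative for $0<\theta<\pi$. The Morse index is defined in Section~\ref{Def}.

\begin{theorem}\label{Main}
Let $n\ge2$, $2\le p<2^*$ and $\lambda>0$.
\begin{itemize}
\item[(a)] Every non-constant positive solution of \eqref{EL} with Morse index at most $n+1$ is monotone.
\item[(b)] If $\lambda\le n$ there is no monotone solution. If $\lambda>n$ there is exactly one monotone solution $u_\lambda$ with a given pole. It has Morse index one, and the kernel of its linearized operator is the $n$-dimensional space generated by rotations. The map $\lambda\mapsto u_\lambda$ is real analytic on $(n,\infty)$.
\end{itemize}
In particular, for every $\lambda>0$ the extremal of \eqref{funct} is unique up to rotations.
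\end{theorem}

\begin{remark}
\textbf{(a)} It follows that the index of a positive solution is either $1$ or at least $n+2$. This gap is optimal, since the constant solution has index $n+2$ for $n<\lambda\le2(n+1)$.\\
\textbf{(b)} The restriction on $p$ is needed. For $p=2^*$ and $\lambda=n$, conformal dilations give a continuum of monotone solutions with the same pole.
\end{remark}

In Kwong's method, the essential point is to control the linearized equation. This is done by comparing its solution with the generator of dilations, whose image under the linearized operator has a simple sign structure. On the sphere only conformal dilations are available. They introduce an additional factor $\cos\theta$, which changes sign at the equator. We replace this comparison with the following estimate, which may be of independent interest.

\begin{proposition}\label{Convex}
Let $u$ be a monotone solution of \eqref{EL}, regarded as a function of $x=\cos\theta\in[-1,1]$. Then $\lambda>n$ and
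\begin{equation}\label{conv}
u\,u''\le\frac p2\,(u')^2 .
\end{equation}
Equivalently, $u^{1-p/2}$ is a convex function of $x$ if $p>2$, and $-\ln u$ is a convex function of $x$ if $p=2$.
\end{proposition}

Here is how the estimate is used. Non-degeneracy amounts to a lower bound for the spectral gap of a one-dimensional diffusion operator built from $u$. As in the variational formula of Chen and Wang \cite{CW}, such a bound follows from a differential inequality for a single increasing test function. We take a particular power of $u$. For this power the terms which change sign at the equator cancel, and \eqref{conv} gives the remaining term the right sign precisely when $p<2^*$. Uniqueness then follows from the shooting scheme of \cite{Co,Kw}. Part (a) adapts to the sphere the reflection arguments of Pacella \cite{Pa}, Pacella and Weth \cite{PW}, and Gladiali, Pacella and Weth \cite{GPW}.
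\medskip

Our first application concerns the basic singularity models of the Ricci flow. On a gradient shrinking soliton, the potential minimizes $\mathcal W$ at the soliton scale \cite{CN}, and the infimum $\mu(g,\tau)$ is monotone on each side of that scale \cite{LW}. For spheres and cylinders we can now describe all minimizers at all scales. We set $u_\lambda\equiv1$ for $\lambda\le n$.

\begin{theorem}\label{Entropy}
Let $g$ be the product metric on $\SS^n\times\RR^m$, with $n\ge2$ and $m\ge0$. Let $\tau>0$ and $\lambda=1/(2\tau)$. Up to isometries, $\mathcal W(g,\cdot,\tau)$ has exactly one minimizer, namely
\[
f(\xi,t)=-2\ln u_\lambda(\xi)+\frac{|t|^2}{4\tau}+\mathrm{const},
\]
and
\begin{equation}\label{mu}
\mu(g,\tau)=\ln\int_{\SS^n}u_\lambda^2+n(n-1)\tau-\frac n2\ln(4\pi\tau)-n .
\end{equation}
The only point at which $\tau\mapsto\mu(g,\tau)$ fails to be real analytic is $\tau=1/(2n)$.
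\end{theorem}

The second application is to Keller's problem, in the setting of \cite{DEL}.

\begin{corollary}\label{Keller}
Let $n/2<q<\infty$ and $M>0$. Among real potentials with $\|V\|_{L^q(\SS^n)}=M$, exactly one, up to rotations, minimizes the lowest eigenvalue of $-\Delta-V$.
\end{corollary}

Section~\ref{Def} fixes the notation, and Section~\ref{Prel} contains two lemmas on monotone solutions. Part (a) of Theorem~\ref{Main} is proved in Section~\ref{First}. Section~\ref{SecConv} contains the proof of Proposition~\ref{Convex} and the resulting spectral estimate. Part (b) is proved in Section~\ref{Second}, and the applications in Section~\ref{Appl}.

\section{Basic definitions and notation}\label{Def}

Integrals over manifolds are taken with respect to the Riemannian measure. For $t>0$ let $\ell_r(t)=(t^r-1)/r$ if $r\ne0$, and $\ell_0(t)=\ln t$. Thus
\begin{equation}\label{ell}
t\,\ell_r'(t)=t^r=1+r\,\ell_r(t).
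\end{equation}
We put $k=p-2\ge0$ and $F(t)=\lambda t\,\ell_k(t)$, so that \eqref{EL} reads $\Delta u+F(u)=0$. Since $F''(t)=\lambda(k+1)t^{k-1}$, the function $F$ is strictly convex. From now on a \textbf{solution} means a smooth positive solution of \eqref{EL}.

\begin{definition}
The \textbf{linearized operator} at a solution $u$, and its quadratic form, are
\[
L=-\Delta-F'(u),\qquad Q(\phi)=\int_{\SS^n}\big(|\nabla\phi|^2-F'(u)\phi^2\big).
\]
The \textbf{Morse index} of $u$ is the number of negative eigenvalues of $L$, counted with multiplicity.
\end{definition}

By \eqref{ell},
\begin{equation}\label{Lu}
Lu=-\lambda u^{k+1},
\end{equation}
so the index is at least one. The only constant solution is $u\equiv1$, for which $L=-\Delta-\lambda$. Its index is at least $n+2$ when $\lambda>n$.

Extremals of \eqref{funct} exist and are smooth and positive. For $p>2$ this follows from the compactness of $W^{1,2}\subset L^p$ and standard elliptic theory. For $p=2$ it is a theorem of Rothaus \cite{Ro}; see also \cite[Chapter 17]{CCG}. If $u$ is the multiple of an extremal which solves \eqref{EL}, the second variation gives $Q\ge0$ on the hyperplane $\{\int u^{p-1}\phi=0\}$. Hence $u$ has index one.

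Given a pole $o\in\SS^n$, we write $x=\xi\cdot o=\cos\theta$ for $\xi\in\SS^n$. For axially symmetric functions a prime denotes $d/dx$, a dot denotes $d/d\theta$, and
\[
\Delta\phi=(1-x^2)\phi''-nx\phi'=\ddot\phi+(n-1)\cot\theta\,\dot\phi .
\]

Finally, we shall use the constants
\[
s=\frac{kn-2}{n+2},\qquad \gamma=\frac{2(k+1)}{n+2},\qquad \e=2-\frac{k(n-2)}2 .
\]
The hypothesis $p<2^*$ says exactly that $\e>0$. One checks directly that
\begin{equation}\label{const}
k-s=\gamma,\qquad 2(s+1)=n\gamma,\qquad \frac k2-s=\frac{\e}{n+2},\qquad s+2-\frac{(n-1)k}2=\frac{(n+1)\e}{n+2}.
\end{equation}

\section{Some preliminary results}\label{Prel}

For $e\in\SS^n$ let $H_e=\{\xi\in\SS^n:\xi\cdot e>0\}$, and let $\sigma_e$ be the reflection in $e^\perp$. If $u$ is a solution, then
\[
w_e=u-u\circ\sigma_e
\]
vanishes on $\partial H_e$ and solves a linear equation $\Delta w+cw=0$ with bounded $c$. We shall use the following form of the strong maximum principle and Hopf's lemma.
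\begin{itemize}
\item[(MP)] Let $w\ge0$ solve such an equation in $H_e$ and vanish on $\partial H_e$. Then either $w\equiv0$, or $w>0$ in $H_e$ with positive inward derivative along $\partial H_e$. In the second case, every function which vanishes on $\partial H_e$ and is sufficiently $C^1$-close to $w$ is positive in $H_e$.
\end{itemize}

\begin{lemma}\label{OneDir}
Let $u$ be a solution. If $w_e>0$ in $H_e$ for one direction $e$, then $u$ is monotone.
\end{lemma}

\begin{proof}
Let $b=\int_{\SS^n}\xi\,u(\xi)\in\RR^{n+1}$. For every $e$,
\begin{equation}\label{bary}
b\cdot e=\int_{H_e}(\xi\cdot e)\,w_e .
\end{equation}
Let $U$ be the set of those $e$ for which $w_e>0$ in $H_e$. It is non-empty by assumption, and open by (MP), applied after rotating nearby hemispheres onto a fixed one. By \eqref{bary} we have $b\ne0$ and $U\subset H_o$, where $o=b/|b|$.

If $e\in\overline U$, then $w_e\ge0$ in $H_e$. By \eqref{bary} and (MP), either $e\cdot o>0$ and $e\in U$, or $e\cdot o=0$ and $w_e\equiv0$. Since $H_o$ is connected, $U=H_o$. Moreover $u$ is invariant under all reflections fixing $o$, so it depends only on $\theta$.

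Given $\xi\neq\pm o$, let $e$ be the unit tangent vector at $\xi$ pointing towards $o$. Then $e\in H_o$ and $\xi\in\partial H_e$, and (MP) gives $-2\dot u(\xi)=\partial_ew_e(\xi)>0$.
\end{proof}

\begin{lemma}\label{Poles}
A monotone solution $u$ with pole $o$ is a smooth function of $x\in[-1,1]$. It satisfies $u'>0$ on the closed interval, and $u(o)>1$.
\end{lemma}

\begin{proof}
Near each pole, a smooth axially symmetric function is a smooth function of $\sin^2\theta$, hence of $x$. We have $u'>0$ in $(-1,1)$ by definition, and at $x=\pm1$ the equation gives $\pm nu'=F(u)$.

If $u'$ vanished at an endpoint, then $u=1$ there. The function $u-1$ would then have one sign on $\SS^n$, vanish at a point, and solve a linear equation with bounded potential. This forces $u\equiv1$, a contradiction. Finally, $F(u(o))>0$ means $u(o)>1$.
\end{proof}

\section{Proof of Theorem \ref{Main}: first part}\label{First}

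Let $u$ be a non-constant solution of index at most $n+1$. Denote by $\kappa(e)$ the first Dirichlet eigenvalue of $L$ in $H_e$.
\medskip

\textsc{Step 1.} There is a direction $e$ with $\kappa(e)\ge0$.
\medskip

Let $\phi_e$ be the positive $L^2$-normalized first Dirichlet eigenfunction in $H_e$, extended by zero. Since $\kappa(e)$ is simple, $e\mapsto\phi_e\in L^2(\SS^n)$ is continuous. Let $\eta_1>0,\eta_2,\dots,\eta_{n+1}$ be the first $n+1$ eigenfunctions of $L$ on $\SS^n$, and set
\[
\Psi_e=\langle\phi_{-e},\eta_1\rangle\,\phi_e-\langle\phi_e,\eta_1\rangle\,\phi_{-e}.
\]
Then $\Psi_{-e}=-\Psi_e$ and $\Psi_e\perp\eta_1$. By the Borsuk--Ulam theorem, for some $e$ the function $\Psi_e$ is also orthogonal to $\eta_2,\dots,\eta_{n+1}$. The index bound yields
\[
0\le Q(\Psi_e)=\langle\phi_{-e},\eta_1\rangle^2\kappa(e)+\langle\phi_e,\eta_1\rangle^2\kappa(-e).
\]
Both coefficients are positive, so $e$ or $-e$ has the required property.
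\medskip

\textsc{Step 2.} If $\kappa(e)\ge0$, then $w_e\le0$ in $H_e$.
\medskip

By the strict convexity of $F$,
\[
Lw_e=F(u)-F(u\circ\sigma_e)-F'(u)w_e\le0,
\]
with strict inequality wherever $w_e\ne0$. Let $\phi$ be the positive part of $w_e$ in $H_e$, extended by zero. If $\phi\not\equiv0$, then $Q(\phi)=\int\phi\,Lw_e<0$, contradicting $\kappa(e)\ge0$.
\medskip

\textsc{Step 3.} The solution $u$ is monotone.
\medskip

Fix $e$ with $\kappa(e)\ge0$. If $w_e\not\equiv0$, then Step 2 and (MP) show that $w_{-e}=w_e$ is positive in $H_{-e}$, and Lemma~\ref{OneDir} applies.

Suppose that $w_e\equiv0$. For a unit vector $\bar e\perp e$, let $R_t$ be the rotation in the plane of $e$ and $\bar e$ with $R_te=\cos t\,e+\sin t\,\bar e$, and put
\[
K=\frac{d}{dt}\Big|_{t=0}u\circ R_t .
\]
Since $u$ is not constant, it is non-constant on some great circle through $e$. We may therefore choose $\bar e$ so that $K\not\equiv0$. We have $LK=0$, and $K$ is odd under $\sigma_e$ because $R_t\sigma_e=\sigma_eR_{-t}$. Thus $0$ is a Dirichlet eigenvalue in $H_e$, necessarily the first one. Replacing $\bar e$ with $-\bar e$ if needed, $K>0$ in $H_e$.

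As $t\to0$,
\[
\frac{w_{R_te}\circ R_t}{2t}=\frac{u\circ R_t-u\circ R_{-t}}{2t}\longrightarrow K\qquad\text{in }C^1(\SS^n),
\]
and all these functions vanish on $\partial H_e$. By (MP), $w_{R_te}>0$ in $H_{R_te}$ for small $t>0$. Lemma~\ref{OneDir} again applies, and part (a) is proved. \qed

\section{A convexity estimate for monotone solutions}\label{SecConv}

Throughout this section $u$ is a monotone solution. By Lemma~\ref{Poles}, the functions
\[
y=\frac{u'}u>0,\qquad \zeta=\frac{y'}{y^2}=\frac{u\,u''}{(u')^2}-1
\]
are smooth on $[-1,1]$. Inequality \eqref{conv} says that $\zeta\le k/2$. In terms of $y$, equation \eqref{EL} is
\begin{equation}\label{y}
(1-x^2)(y'+y^2)-nxy+\lambda\,\ell_k(u)=0.
\end{equation}
Differentiate \eqref{y}, use $(\ell_k(u))'=y\,(1+k\,\ell_k(u))$, and eliminate $\ell_k(u)$ by means of \eqref{y}. The result is
\[
(1-x^2)\big[y''+(2-k)yy'-ky^3\big]-x\big[(n+2)y'+(2-kn)y^2\big]+(\lambda-n)y=0 .
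\]
Since $y'=\zeta y^2$ and $y''=\zeta'y^2+2\zeta^2y^3$, division by $y^2$ gives
\begin{equation}\label{zeta}
(1-x^2)\big[\zeta'+y\,(2\zeta-k)(\zeta+1)\big]-(n+2)\,x\,(\zeta-s)+\frac{\lambda-n}{y}=0 .
\end{equation}

\begin{proof}[Proof of Proposition \ref{Convex}]
We first show that $\lambda>n$. Write
\[
(2\zeta-k)(\zeta+1)=(\zeta-s)(2\zeta+2s+2-k)-(k-2s)(s+1),
\]
and let $B$ be a primitive of $y\,(2\zeta+2s+2-k)$. Then \eqref{zeta} becomes
\[
\Big((1-x^2)^{\frac n2+1}e^B(\zeta-s)\Big)'=(1-x^2)^{\frac n2}e^B\Big[(k-2s)(s+1)(1-x^2)\,y+\frac{n-\lambda}y\Big].
\]
The left-hand side has zero integral over $[-1,1]$, and $(k-2s)(s+1)>0$ by \eqref{const}. Hence $\lambda>n$.

Next, set
\[
Z=(1-x^2)^{\frac n2+1}(u')^2\Big(\zeta-\frac k2\Big),\qquad D=\e x-\frac{\lambda-n}y .
\]
We have $y(\zeta+1)=u''/u'$ and $(n+2)(\zeta-s)=(n+2)(\zeta-k/2)+\e$. Therefore \eqref{zeta} and $(1/y)'=-\zeta$ give
\[
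Z'=(1-x^2)^{\frac n2}(u')^2D,\qquad D'=\e+(\lambda-n)\,\zeta .
\]
Suppose that $Z$ is positive somewhere. Since $Z(\pm1)=0$, there is an interval $(x_1,x_2)\subset(-1,1)$ on which $Z>0$, with $Z(x_1)=Z(x_2)=0$. On this interval $\zeta>k/2\ge0$, so $D$ is strictly increasing. But $Z'$ must be positive at some point of the interval and negative at a later point, and it has the sign of $D$. This contradiction shows that $Z\le0$, which is \eqref{conv}.
\end{proof}

We now apply the estimate to the linearized equation. Define
\[
\rho=u^2(1-x^2)^{\frac n2},\qquad \omega=u^{k+2}(1-x^2)^{\frac n2-1},
\]
\[
A\psi=\frac{(\rho\psi')'}{\omega}=u^{-k}\big[(1-x^2)(\psi''+2y\psi')-nx\psi'\big].
\]
By \eqref{Lu}, every axially symmetric $\psi$ satisfies
\begin{equation}\label{conj}
L(u\psi)=-u^{k+1}(A\psi+\lambda\psi).
\end{equation}

\begin{lemma}\label{Test}
The function $h=\ell_s(u)$ satisfies $h'>0$ and $(Ah+\lambda h)'<0$ in $(-1,1)$.
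\end{lemma}

\begin{proof}
We have $h'=u^sy>0$ and $h''=u^s(y'+sy^2)$. Hence $Ah=u^{s-k}G$, where by \eqref{y}
\[
G=(1-x^2)\big(y'+(s+2)y^2\big)-nxy=(s+1)(1-x^2)y^2-\lambda\,\ell_k(u).
\]
Differentiating the second expression gives
\[
G'=2(s+1)\,y\,\big[(1-x^2)y'-xy\big]-\lambda u^ky .
\]
Since $\lambda h'=u^{s-k}\cdot\lambda u^ky$, it follows that
\[
(Ah+\lambda h)'=u^{s-k}y\,\Big\{(s-k)G+2(s+1)\big[(1-x^2)y'-xy\big]\Big\}.
\]
Now insert the first expression for $G$, and use $s-k=-\gamma$ and $2(s+1)=n\gamma$. The terms in $xy$ cancel, and we are left with
\[
(Ah+\lambda h)'=-\gamma\,u^{s-k}y^3(1-x^2)\big[s+2-(n-1)\zeta\big].
\]
By Proposition~\ref{Convex} and \eqref{const}, the last bracket is at least $(n+1)\e/(n+2)>0$.
\end{proof}

\begin{lemma}\label{Gap}
Let $0<\nu\le\lambda$, and let $\psi$ be the solution of $A\psi=-\nu\psi$ on $(-1,1]$ which is smooth at $x=1$ and has $\psi(1)=1$. Then, as $x\to-1$,
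\[
\psi\to-\infty,\qquad \rho\psi\to0,\qquad \rho\psi'\to c_0\quad\text{for some }c_0>0 .
\]
\end{lemma}

\begin{proof}
Put $I=\rho\psi'$ and $J=\rho h'$. Then $I'=-\nu\omega\psi$, $J'=\omega Ah$, and $J>0$ in $(-1,1)$. The function
\[
\Omega=\frac{I'J-IJ'}{\omega}=-\nu\psi J-I\,Ah
\]
vanishes at $x=1$. Using $\psi'J=Ih'$ we find
\[
\Omega'=-I\,(Ah+\nu h)'.
\]
By Lemma~\ref{Test} and $\nu\le\lambda$, the derivative $\Omega'$ has the sign of $I$ in $(-1,1)$.

For $x$ slightly less than $1$ we have $I(x)=\nu\int_x^1\omega\psi>0$. On any interval $(x_0,1)$ where $I>0$, we have $\Omega<0$, so $I/J$ is decreasing. Thus $I$ cannot vanish at $x_0$ if $x_0>-1$. We conclude that $I>0$ in all of $(-1,1)$. Hence $\psi$ is increasing, and $\Omega$ stays below a negative constant near $x=-1$. In particular $\psi$ is not smooth at $-1$, for otherwise $\Omega$ would tend to zero there.

Let $\tilde\psi$ be the solution of the same equation which is smooth at $-1$ and has $\tilde\psi(-1)=1$. The Wronskian $c_0=\rho(\psi'\tilde\psi-\psi\tilde\psi')$ is a non-zero constant, and near $-1$
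\[
(\psi/\tilde\psi)'=\frac{c_0}{\rho\,\tilde\psi^2}.
\]
Here $\rho$ is comparable to $(1+x)^{n/2}$, with $n\ge2$. Integration shows that $|\psi|\to\infty$ and $\rho\psi\to0$, and then $\rho\psi'\to c_0$. Since $\psi$ is increasing, $c_0>0$ and $\psi\to-\infty$.
\end{proof}

\section{Proof of Theorem \ref{Main}: second part}\label{Second}

By Proposition~\ref{Convex}, there are no monotone solutions when $\lambda\le n$. In that case part (a) shows that extremals are constant. When $\lambda>n$, an extremal gives a solution of index one. This solution is not constant, so it is monotone by part (a). It remains to prove non-degeneracy, uniqueness and analytic dependence. We fix $\lambda>n$ and a pole $o$.

\subsection{Non-degeneracy}

\begin{lemma}\label{Nondeg}
Every monotone solution $u$ has index one, and
\[
\ker L=\{K_e:\ e\in o^\perp\},\qquad\text{where }K_e(\xi)=(\xi\cdot e)\,u'(\xi\cdot o).
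\]
\end{lemma}

\begin{proof}
For a unit vector $e\perp o$, the function $K_e$ is the derivative of $u$ along a rotation in the plane of $e$ and $o$. Hence $LK_e=0$. Since $K_e$ is positive in $H_e$ and vanishes on $\partial H_e$, it is the first Dirichlet eigenfunction there, with eigenvalue $0$.

Let $\phi$ be an eigenfunction of $L$ with non-positive eigenvalue, orthogonal to all the $K_e$. For each unit $e\perp o$, the function $\phi-\phi\circ\sigma_e$ solves the same eigenvalue equation in $H_e$ and vanishes on the boundary. It is therefore a multiple of $K_e$, and by orthogonality it is zero. Thus $\phi$ is axially symmetric.

On axially symmetric functions, \eqref{conj} gives
\[
Q(u\psi)=|\SS^{n-1}|\int_{-1}^1\big(\rho\,(\psi')^2-\lambda\,\omega\,\psi^2\big)\,dx .
\]
The operator $-A$ is the restriction to such functions of the elliptic operator $-u^{-k-2}\operatorname{div}(u^2\nabla\,\cdot\,)$, which is self-adjoint for the weight $u^{k+2}$. It has discrete spectrum and smooth eigenfunctions, and its lowest eigenvalue $0$ is simple. By Lemma~\ref{Gap} it has no eigenvalue in $(0,\lambda]$. Hence $Q$ has index one and trivial kernel on axially symmetric functions.
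\end{proof}

\subsection{Uniqueness}

For $a>1$, let $U_a(\theta)$ solve
\[
\ddot U+(n-1)\cot\theta\,\dot U+F(U)=0,\qquad U(0)=a,\quad \dot U(0)=0 .
\]
The solution is unique as long as it is positive. On compact subintervals of $[0,\pi)$ where this holds, $U_a$ and $\dot U_a$ are continuously differentiable in $a$. The flux
\[
\Phi_a(\theta)=-\sin^{n-1}\theta\;\dot U_a(\theta)=\int_0^\theta F(U_a(t))\sin^{n-1}t\,dt
\]
is positive for $\theta>0$ as long as $U_a>1$.

Let $T(a)\in(0,\pi]$ be the largest number such that $U_a>0$ and $\dot U_a<0$ on $(0,T(a))$. By continuous dependence and the preceding observation, the condition $T(a)>\theta_1$ is open in $a$ for each $\theta_1$. Both $U_a$ and $\Phi_a$ have finite non-negative limits at $T(a)$, which we use as their values there. The half-line $(1,\infty)$ is the disjoint union of
\begin{align*}
\mathcal N&=\{a:\ T(a)<\pi,\ U_a(T(a))=0\},\\
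\mathcal P&=\{a:\ T(a)<\pi,\ U_a(T(a))>0,\ \dot U_a(T(a))=0\},\\
\mathcal G&=\{a:\ T(a)=\pi\}.
\end{align*}

\begin{lemma}\label{Open}
The sets $\mathcal N$ and $\mathcal P$ are open. The monotone solutions with pole $o$ are exactly the $U_a$ with $a\in\mathcal G$.
\end{lemma}

\begin{proof}
Write $T=T(a)$. We first claim that $U_a(T)$ and $\Phi_a(T)$ cannot both vanish. For $0<t<1$ we have $|F(t)|\le\lambda t|\ln t|$, and $t|\ln t|$ is increasing near $0$. If both vanished, then for $\theta$ close to $T$,
\[
-\dot U_a(\theta)=\sin^{1-n}\theta\int_\theta^T|F(U_a(t))|\sin^{n-1}t\,dt\le C\,U_a(\theta)\,|\ln U_a(\theta)| .
\]
So $\ln|\ln U_a|$ would stay bounded as $\theta\to T$, contradicting $U_a(T)=0$.

Let $a\in\mathcal G$. Since $U_a$ is bounded and $\sin^{1-n}\theta$ is not integrable at $\pi$, we have $\Phi_a(\pi)=0$. Hence $U_a(\pi)>0$ and $\dot U_a=O(\pi-\theta)$. Thus $U_a$ is a positive $C^1$ weak solution on $\SS^n$, and so a monotone solution. The converse follows from Lemma~\ref{Poles}.

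Let $a\in\mathcal P$. Uniqueness for the initial value problem at $T$ gives $U_a(T)\ne1$, so $\ddot U_a(T)\ne0$. Since $\dot U_a<0$ before $T$, we have $\ddot U_a(T)>0$. For small $\delta>0$ it follows that $U_a>0$ on $[0,T+\delta]$ and $\dot U_a(T+\delta)>0$. These conditions persist for nearby initial values, so $\mathcal P$ is open.

Let $a\in\mathcal N$. By the claim, $\Phi_a(T)=3c>0$. Choose $\delta>0$ with $T+\delta<\pi$ and $\delta\sup_{(0,1]}|F|<c$. Then choose $\theta_1<T$ with
\[
\Phi_a(\theta_1)>2c,\qquad U_a(\theta_1)<\min\{1,c\delta\}.
\]
For $\tilde a$ near $a$ the same inequalities hold, and $T(\tilde a)>\theta_1$. Between $\theta_1$ and $\min\{\theta_1+\delta,T(\tilde a)\}$ we then have $\Phi_{\tilde a}>c$, and so $\dot U_{\tilde a}<-c$. Thus $U_{\tilde a}$ reaches zero before $\theta_1+\delta$, and $\tilde a\in\mathcal N$.
\end{proof}

\begin{lemma}\label{Sides}
Let $a_0\in\mathcal G$. If $a$ is sufficiently close to $a_0$, then $a\in\mathcal N$ when $a>a_0$, and $a\in\mathcal P$ when $a<a_0$.
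\end{lemma}

\begin{proof}
Let $u=U_{a_0}$ and $\varphi=\partial_aU_a|_{a=a_0}$. By \eqref{conj}, $\varphi=u\psi/a_0$, where $\psi$ is the function of Lemma~\ref{Gap} with $\nu=\lambda$.

Put $\Lambda=F'(a_0+1)>0$. Let $\chi$ be the axially symmetric solution of $\Delta\chi+\Lambda\chi=0$ which is smooth at $\theta=\pi$ and equals $1$ there. Then $\chi>0$ and $\dot\chi>0$ just before $\pi$. For a function $w$ of $\theta$, set
\[
W[w]=\sin^{n-1}\theta\,(\dot w\chi-w\dot\chi)=-(1-x^2)^{\frac n2}(w'\chi-w\chi').
\]
By Lemma~\ref{Gap}, as $\theta\to\pi$ we have $\varphi\to-\infty$, while $W[\varphi]$ tends to a negative limit. Fix $\theta_1<\pi$ such that $\chi,\dot\chi>0$ on $[\theta_1,\pi)$, and such that $\varphi<0$ and $W[\varphi]<0$ at $\theta_1$.

For $a\ne a_0$ close to $a_0$ we have $T(a)>\theta_1$, and
\[
w=\frac{U_a-u}{a-a_0}
\]
also satisfies $w<0$ and $W[w]<0$ at $\theta_1$. On $[\theta_1,T(a))$ it solves $\Delta w+cw=0$, where $c\le\Lambda$ by the convexity of $F$. Hence
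\[
\frac{d}{d\theta}W[w]=(\Lambda-c)\,w\chi\sin^{n-1}\theta,\qquad
\frac{d}{d\theta}\Big(\frac w\chi\Big)=\frac{W[w]}{\chi^2\sin^{n-1}\theta}.
\]
As long as $w<0$, the function $W[w]$ is non-increasing and $w/\chi$ is decreasing. It follows that on all of $[\theta_1,T(a))$,
\[
w<0,\qquad W[w]\le W[w](\theta_1)<0,\qquad \dot w<0,
\]
where the last inequality uses $\dot\chi>0$.

If $T(a)=\pi$, integration would give $w\to-\infty$, although $U_a$ and $u$ are bounded. So $T(a)<\pi$. If $a>a_0$, then $\dot U_a(T(a))\le\dot u(T(a))<0$, so $a\in\mathcal N$. If $a<a_0$, then $U_a(T(a))\ge u(T(a))>0$, so $a\in\mathcal P$.
\end{proof}

We can now finish the proof of Theorem~\ref{Main}. By Lemmas~\ref{Open} and \ref{Sides}, the set $\mathcal G$ is closed and discrete in $(1,\infty)$. If it had more than one point, it would have two consecutive points $a_1<a_2$. The interval $(a_1,a_2)$ would be covered by the disjoint open sets $\mathcal N$ and $\mathcal P$. By Lemma~\ref{Sides} it would meet $\mathcal N$ near $a_1$ and $\mathcal P$ near $a_2$, which is impossible. Hence the monotone solution $u_\lambda$ with pole $o$ is unique, and so is the extremal up to rotations.

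For the dependence on $\lambda$, consider the map $(\lambda,u)\mapsto\Delta u+\lambda u\,\ell_k(u)$. It is real analytic on positive axially symmetric functions of class $C^{2,\alpha}$. By Lemma~\ref{Nondeg}, its derivative in $u$ at $(\lambda,u_\lambda)$ is invertible in this class. The implicit function theorem gives a local analytic branch of solutions through $u_\lambda$. At $u_\lambda$ the operator $L$ has exactly $n+1$ non-positive eigenvalues, so nearby solutions have index at most $n+1$. By part (a) they are monotone, and by symmetry and continuity their pole is $o$. The branch therefore coincides with $\lambda\mapsto u_\lambda$. \qed

\begin{remark}
Theorem~\ref{Main} also determines the least energy solutions of the Neumann problem of Lin, Ni and Takagi \cite{LNT} on a hemisphere. By even reflection they correspond to the extremals on $\SS^n$ which are symmetric across the boundary. For $\lambda>n$, these are the multiples of $u_\lambda$ with pole on the boundary. They are thus unique up to isometries of the hemisphere.
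\end{remark}

\section{Minimizers of the entropy and optimal potentials}\label{Appl}

\subsection{Spheres and cylinders}

On a manifold $(N,g)$ of dimension $d$ with scalar curvature $R$, Perelman's entropy is
\[
\mathcal W(g,f,\tau)=\int_N\big[\tau(|\nabla f|^2+R)+f-d\big](4\pi\tau)^{-\frac d2}e^{-f}.
\]
Its infimum $\mu(g,\tau)$ is taken over those $f$ for which $v=(4\pi\tau)^{-d/4}e^{-f/2}$ belongs to $W^{1,2}(N)$ and has unit $L^2$ norm; as usual, $v$ is allowed to vanish. If $R$ is constant and $\lambda=1/(2\tau)$, then
\begin{equation}\label{WE}
\mathcal W(g,f,\tau)=4\tau E_N(v)+\tau R-\frac d2\ln(4\pi\tau)-d,\qquad
E_N(v)=\int_N\big(|\nabla v|^2-\lambda v^2\ln v\big).
\end{equation}
On the manifolds considered here, the positive part of $v^2\ln v$ is integrable by the Sobolev inequality. So $E_N$ is well defined with values in $(-\infty,+\infty]$. We write $E_N^*$ for its infimum.

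We use the sharp Euclidean Log Sobolev inequality with its equality cases, due to Carlen \cite{Ca}. It states that $\mu=0$ on $\RR^m$ for every $\tau$, and that the only minimizers are $f(t)=|t-t_0|^2/(4\tau)$, $t_0\in\RR^m$.

\begin{proof}[Proof of Theorem \ref{Entropy}]
Suppose first that $m=0$. By Theorem~\ref{Main} with $p=2$, the minimizers are the rotations of $v=u_\lambda/\|u_\lambda\|_{L^2}$. Multiplying \eqref{EL} by $u_\lambda$ and integrating gives
\[
E_{\SS^n}^*=\lambda\ln\|u_\lambda\|_{L^2}.
\]
Together with \eqref{WE}, this is \eqref{mu}.

For $m\ge1$ we examine equality in the usual tensorization argument. Let $N=\SS^n\times\RR^m$, let $v\ge0$ be admissible, and set $\beta(t)=\|v(\cdot,t)\|_{L^2(\SS^n)}$. Then $\beta\in W^{1,2}(\RR^m)$ has unit $L^2$ norm. For almost every $t$,
\begin{align}
\int_{\SS^n}|\nabla_tv|^2&\ge|\nabla\beta|^2,\label{T1}\\
\int_{\SS^n}\big(|\nabla_\xi v|^2-\lambda v^2\ln v\big)&\ge E_{\SS^n}^*\,\beta^2-\lambda\beta^2\ln\beta.\label{T2}
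\end{align}
Integrating in $t$, we obtain
\[
E_N(v)\ge E_{\SS^n}^*+E_{\RR^m}(\beta)\ge E_{\SS^n}^*+E_{\RR^m}^* .
\]
Products of minimizers give equality, so \eqref{mu} holds for every $m$.

Conversely, let $v$ be a minimizer. Then $\beta$ is one of Carlen's Gaussians, and in particular it is smooth and positive. Equality in \eqref{T2} says that $v(\cdot,t)/\beta(t)$ is an extremal on $\SS^n$ for almost every $t$. The difference between the two sides of \eqref{T1} equals $\beta^2\int_{\SS^n}|\nabla_t(v/\beta)|^2$, so $v/\beta$ does not depend on $t$. Thus $f$ has the stated form.

By Theorem~\ref{Main}, the right-hand side of \eqref{mu} is real analytic for $\tau\ne1/(2n)$. Let $\mu_0(\tau)$ be the same expression with $u_\lambda$ replaced by $1$. It is analytic on $(0,\infty)$. We have $\mu=\mu_0$ for $\tau\ge1/(2n)$, and $\mu<\mu_0$ for $\tau<1/(2n)$, where constants do not minimize. Hence $\mu$ is not analytic at $1/(2n)$.
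\end{proof}

\subsection{Keller's problem}

\begin{proof}[Proof of Corollary \ref{Keller}]
We use the duality argument of \cite{DEL}. Let $p=2q/(q-1)\in(2,2^*)$, and for $\alpha>0$ put
\[
S(\alpha)=\min\Big\{\int_{\SS^n}\big(|\nabla v|^2+\alpha v^2\big):\ \|v\|_{L^p}=1\Big\}.
\]
The function $S$ is concave, and it is strictly increasing because the minimum is attained. Testing with constants shows that $S(\alpha)\to0$ as $\alpha\to0$. The compactness of $W^{1,2}\subset L^p$ shows that $S(\alpha)\to\infty$ as $\alpha\to\infty$. So there is exactly one $\alpha$ with $S(\alpha)=M$.

Let $\|V\|_{L^q}=M$, and let $v\ge0$ be a first eigenfunction of $-\Delta-V$ with $\|v\|_{L^p}=1$. By H\"older's inequality,
\[
\int_{\SS^n}Vv^2\le M\le\int_{\SS^n}\big(|\nabla v|^2+\alpha v^2\big).
\]
Hence the lowest eigenvalue is at least $-\alpha$. Equality forces $v$ to be an extremal of \eqref{funct} with $\lambda=(p-2)\alpha$, and $V=Mv^{p-2}$. Conversely, each such potential attains $-\alpha$. By Theorem~\ref{Main}, it is unique up to rotations.
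\end{proof}

\end{document}
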